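# Jacquet–Rallis transfer for functions of polynomial type

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Fix $n\ge0$. Let $\mathbf E$ be the space of complex matrices
$$x=(X,v,w)=\begin{pmatrix}X&v\\ w&0\end{pmatrix},$$
where $X$ has size $n\times n$, $v$ is a column and $w$ is a row. The group $\mathbf G=GL_n(\mathbb C)$ acts on $\mathbf E$ by conjugation. This action has real forms $(H^\sigma,E^\sigma)$, $\sigma\in\{s,0,1,\dots,n\}$, defined as follows. For $\sigma=s$ take real matrices. For $p\in[0,n]$ choose a diagonal matrix $J$ with $p$ entries $1$ and $n-p$ entries $-1$, and put
$$H^p=\{h;\ h^*Jh=J\},\qquad E^p=\{x;\ X^*=JXJ,\ w=v^*J\}.$$

Put $q_k=wX^kv$ and $Q=q_0$. The coefficients of $\det(\lambda-X)$ and $q_0,\dots,q_{n-1}$ freely generate $\mathbb C[\mathbf E]^{\mathbf G}$. They define maps $\operatorname{inv}:E^\sigma\to B=\mathbb R^{2n}$. Let $B'\subset B$ be the set where the matrix $(q_{k+l})_{0\le k,l<n}$ is invertible, and $B'_p$ the part where it has signature $(p,n-p)$. Points over $B'$ are called *regular*. The regular points of $E^s$ form a principal $H^s$-bundle over $B'$, and those of $E^p$ form a principal $H^p$-bundle over $B'_p$.

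For $\sigma=s$ put $\eta(h)=\operatorname{sgn}\det h$ and $\omega(x)=\operatorname{sgn}\det(v,Xv,\dots,X^{n-1}v)$. For $\sigma\neq s$ put $\eta=\omega=1$. The orbital integral of a Schwartz function $f$ on $E^\sigma$ is
$$O^\sigma(f)(b)=\int_{H^\sigma}f(hx)\,\omega(hx)\,dh\qquad(b\in B',\ \operatorname{inv}(x)=b),$$
taken to be $0$ if there is no such $x$. A family $g=(g^\sigma)$ of Schwartz functions is *matching* if $O^s(g^s)=\sum_pO^p(g^p)$. One then says that $g^s$ and $(g^p)_p$ are transfers of each other. This is the local comparison, at a real place, in the approach of Jacquet and Rallis [JR] to the Gan–Gross–Prasad conjecture.

**0.2.** Let $\varphi(x)=e^{-\pi\operatorname{tr}(xx^*)}$. A function on $E^\sigma$ is of *polynomial type* if it is a polynomial times $\varphi$. Let $\mathcal P^\sigma$ be the space of such functions.

Take $n=1$. The substitution $h\mapsto h\mp Q/h$ shows that $O^s((v\pm w)\varphi)$ equals $2e^{-\pi X^2-2\pi|Q|}$ where $\pm Q>0$, and vanishes where $\pm Q<0$. Up to constants these are $O^1(\varphi)$ and $O^0(\varphi)$. So both unitary Gaussians have transfers of polynomial type.

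**0.3.** Mihatsch, Sankaran and Yang [MSY2, Conjecture 1.2] conjectured that this is a general phenomenon:

(a) *Every element of $\mathcal P^s$ has a transfer in $\bigoplus_p\mathcal P^p$, and every element of $\bigoplus_p\mathcal P^p$ has a transfer in $\mathcal P^s$.*

(They work on $\mathfrak{gl}_{n+1}$. The corner entry, omitted here, is invariant and splits off as a tensor factor.) They proved (a) for $n=2$ in [MSY2]. For general $n$, their construction in [MSY1] transfers the functions of polynomial type on the positive definite form.

Earlier, W. Zhang [Z1] proved the existence of transfer over $p$-adic fields, and Xue [X] proved that over $\mathbb R$ a dense set of Schwartz functions admit Schwartz transfers. Statement (a) is not a special case of the existence of Schwartz transfers, since it prescribes the shape of the transfer.

We prove (a) for every $n$ (Theorem 4.1). We also find the kernel of $O^\sigma$ on $\mathcal P^\sigma$, and we show that the $n+1$ unitary Gaussians generate the common space of orbital integrals under invariant differential operators.

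**0.4.** The method also answers a question about distributions.

(a) *Do the regular orbital integrals span a weakly dense subspace of the space of $(H^\sigma,\eta)$-equivariant tempered distributions on $E^\sigma$?*

A density statement of this kind was proposed, over $p$-adic fields, in the introduction of [AGRS]. Chaudouard and Zydor [CZ] proved that the geometric terms of the Jacquet–Rallis trace formula lie in this weak closure. We show that the answer to (a) is yes, and that the same holds for $GL_n(\mathbb R)$ with the trivial character (Theorem 5.1).

**0.5.** The guiding idea is taken from Lusztig [L]. An equivariant object is severely constrained if both it and its Fourier transform are supported on a null cone [L, 0.2], and the constraint can be read on its singular support [L, 3.8]. We show that the obstruction to 0.3(a) is such an object for the cone $Q=0$, and that its singular support is too small for it to be nonzero.

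A Gaussian has full support, so the idea does not apply to it directly. We therefore continue the Gaussian analytically until, up to the Weil representation, it becomes a measure on a subspace on which $Q$ is definite (§3). Away from $Q=0$, the transfer problem for such measures is problem 0.3(a) for $n-1$ (§4).

Induction through $Q\neq0$, combined with Fourier transform, comes from [Z1] and from Beuzart-Plessis's proof of the fundamental lemma [BP]. The arguments of [Z1] and [CZ] end with an uncertainty principle due to Aizenbud [A]. Boundary values of analytically continued vectors are used in another setting in [GKO]. Two substantial results are quoted without proof: the compatibility of transfer with a partial Fourier transform (1.3), and a simplicity theorem of Losev (2.1).

**0.6. Notation.** We drop $\sigma$ when it is fixed, and put $K=H\cap U(n)$. We write $E=\mathfrak X\oplus W$ and $x=(X,y)$ with $y=(v,w)$. The Schwartz space is $\mathcal S(E)$. For a distribution $u$ and $k\in K$, put $(k\cdot u)(g)=u(g\circ k)$.

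Let $\mathcal D$ be the algebra of polynomial differential operators on $\mathbf E$. It acts on tempered distributions on every $E^\sigma$, and $a\mapsto a^t$ denotes its formal transpose. We regard $\mathfrak g=\operatorname{Lie}\mathbf G$ as a space of vector fields in $\mathcal D$, and put $\mathcal A=\mathcal D^{\mathbf G}$. If $M$ is a space of distributions stable under $\mathcal D$ and $K$, put
$$M^0=\mathfrak gM+\sum_{k\in K}(k-\eta(k))M.$$
Clearly $O$ vanishes on $(\mathcal P^\sigma)^0$.

## Contents

1. Orbital integrals and null families.
2. A vanishing criterion.
3. Boundary values of Gaussians.
4. Descent and transfer.
5. Density of regular orbital integrals.

## 1. Orbital integrals and null families

**1.1.** For regular $x$, the matrices with columns $X^kv$ and with rows $wX^k$ $(0\le k<n)$ are invertible. Hence the entries of $h^{\pm1}$ are bounded by a polynomial in $\|hx\|$, locally uniformly in $x$. So $O(f)$ converges and is smooth on $B'$.

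Dividing an invariant top form on $\mathbf E$ by one on $\mathbf G$ gives a nowhere vanishing top form on $B'$. Let $db$ be its absolute value. We normalize Lebesgue measure on each $E^\sigma$ so that
$$\int_Ef\,\omega\,(\gamma\circ\operatorname{inv})\,dx=\int_{B'}O(f)\,\gamma\,db.\tag{a}$$
For a matching family $g$, put $\gamma_g=O^s(g^s)$. The bundles in 0.1 are locally trivial, so every element of $C_c^\infty(B')$ is of the form $\gamma_g$.

**1.2.** Invariant operators act in the same way on all real forms:

(a) *For $a\in\mathcal A$ there is a differential operator $a_B$ on $B'$, independent of $\sigma$, such that $O^\sigma(af)=a_BO^\sigma(f)$.*

Indeed, $a^t$ acts on $\mathbb C[\mathbf E]^{\mathbf G}$ by a differential operator $a'$ on $B$. By Taylor's formula, the identity $a^t(\gamma\circ\operatorname{inv})=(a'\gamma)\circ\operatorname{inv}$ extends from polynomial to smooth $\gamma$. Take $\gamma\in C_c^\infty(B')$ and integrate by parts in 1.1(a), noting that $\omega$ is locally constant on the regular set. This gives (a), with $a_B$ the transpose of $a'$ for $db$.

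Thus $\mathcal A$ preserves matching families. So do the multiplications $S_t$ by $e^{2\pi itQ}$ $(t\in\mathbb R)$ and the dilations $y\mapsto ty$ $(t>0)$.

**1.3.** Let $F$ be the Fourier transform in $y$, with kernel $e^{2\pi i(wv'+w'v)}$ and the self-dual measure. It commutes with $H$. The following theorem is due to Xue [X], after [Z1]; see also [Z2, Appendix].

(a) *There are fourth roots of unity $\kappa_\sigma$ such that $\mathbf F:(g^\sigma)\mapsto(\kappa_\sigma Fg^\sigma)$ preserves matching families.*

Since $\mathbf F^4=1$, the same is true of $\mathbf F^{-1}$.

**1.4.** Call a tempered distribution $u$ on $E$ *admissible* if $h\mapsto u(g\circ h)$ is integrable on $H$ for all $g\in\mathcal S(E)$. For $f\in\mathcal P$ and $z\in\mathbb C$, put $f_z(X,y)=f(X,e^zy)$, using the entire extension of $f$.

(a) *Schwartz functions are admissible. If $f\in\mathcal P$ and $0\le\operatorname{Im}z\le\pi/4$, then $f_z$ is admissible. For fixed $f,g$ and for $z$ in a compact part of this strip, the functions $h\mapsto f_z(g\circ h)$ have a common integrable majorant.*

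To prove this, write $H=K\exp(\mathfrak a)K$ with $\mathfrak a$ an abelian space of Hermitian matrices. Choose orthonormal coordinates $x_l$ on $\mathfrak X$ and on $W$ in which each $a\in\exp\mathfrak a$ is diagonal, with entries $a_l>0$.

Let $u$ be one of the functions in (a). All partial Fourier transforms of $k\cdot u$ in these coordinates are bounded by a fixed polynomial, uniformly in $k\in K$ and in $z$. For $f_z$ this holds because it is a finite sum of products of functions $x_l^de^{-cx_l^2}$, where $\operatorname{Re}c\ge0$ and $|c|$ is bounded above and below.

Apply Parseval's formula in the variables with $a_l<1$, and rescale so as to remove $a$ from the argument of $g$. The rescaling only shrinks the arguments of the transform of $u$. We obtain
$$|u(g\circ k_1ak_2)|\le C\prod_{a_l>1}a_l^{-1}.$$
The density of Haar measure in the Cartan decomposition is at most a constant times the product of the eigenvalues $>1$ of $\operatorname{Ad}(a)$. Since $\mathfrak X\cong\operatorname{Lie}H$, the factors coming from $\mathfrak X$ cancel this density. The group $\exp\mathfrak a$ acts on $W$ faithfully and with determinant $1$, so the remaining factors have product at most $e^{-c\|\log a\|}$ for some $c>0$. This proves (a).

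**1.5.** For admissible $u$, put
$$[u,g]=\int_Hu(g\circ h)\,\eta(h)\,dh.$$
If $f$ is a Schwartz function, then 1.1(a) gives
$$[f,g]=\int_{B'}O(f)O(g)\,db.\tag{a}$$
The use of Fubini's theorem is justified by 1.4(a), applied to positive Schwartz majorants of $|f|$ and $|g|$.

Call a family $u=(u^\sigma)$ of admissible distributions *null* if $\sum_\sigma[u^\sigma,g^\sigma]=0$ for every matching $g$. For a family $f$ of Schwartz functions this sum is $\int\big(\sum_\sigma O^\sigma(f^\sigma)\big)\gamma_g\,db$. Hence:

(b) *A family $f$ of Schwartz functions is null if and only if $\sum_\sigma O^\sigma(f^\sigma)=0$.*

Transposing the operators of 1.2 and 1.3, we also get:

(c) *Admissible families, and null families, are preserved by $\mathcal A$, by $S_t$, by $\mathbf F^{\pm1}$ and by positive dilations of $y$.*

## 2. A vanishing criterion

**2.1.** In this section $n\ge1$. Put $\bar{\mathcal A}=\mathcal A/(\mathcal D\mathfrak g)^{\mathbf G}$. Since $\mathbf G$ is reductive, $(\mathcal D\mathfrak g)^{\mathbf G}=(\mathfrak g\mathcal D)^{\mathbf G}$. So $\bar{\mathcal P}^\sigma=\mathcal P^\sigma/(\mathcal P^\sigma)^0$ is an $\bar{\mathcal A}$-module.

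Let $\mathcal A_\lambda(n,r)$ be the quantized Gieseker algebra: the quantum Hamiltonian reduction by $\mathbf G$, at the character $\lambda\operatorname{tr}$, of the differential operators on $\operatorname{End}(\mathbb C^n)\oplus\operatorname{Hom}(\mathbb C^n,\mathbb C^r)$. Here $\lambda$ is normalized so that the symmetrically ordered moment map corresponds to $\lambda=-r/2$. Losev [Lo, Theorems 1.1 and 1.3] proved that $\mathcal A_\lambda(n,r)$ is simple whenever $\lambda$ is a rational number in $(-r,0)$ with denominator at most $n$.

Fourier transform in $v$ identifies $\bar{\mathcal A}$ with one of the algebras $\mathcal A_\lambda(n,2)$. As $\mathfrak g$ acts on $\mathbf E$ with trace zero, our moment map is symmetrically ordered, so $\lambda=-1$. Therefore:

(a) *$\bar{\mathcal A}$ has no two-sided ideals other than $0$ and $\bar{\mathcal A}$.*

**2.2.** Filter $\mathcal D$ and $\mathcal A$ by total degree in coordinates and derivatives. Identify $T^*\mathbf E$ with the space $\mathbf T$ of pairs $(x,x')\in\mathbf E\times\mathbf E$ by the form $-2\pi\operatorname{tr}(xx')$. Then $\operatorname{gr}\mathcal A=R:=\mathbb C[\mathbf T]^{\mathbf G}$.

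For a finitely generated $\bar{\mathcal A}$-module $N$, let $\mathfrak r(N)\subset R$ be the radical of the annihilator of $\operatorname{gr}N$. It is the same for all good filtrations, and it defines the singular support of $N$.

The operators $Q$ and $\square=\sum_l\partial_{v_l}\partial_{w_l}$ generate a Lie algebra $\mathfrak s\cong\mathfrak{sl}_2$ in $\mathcal A$. Its action by commutators preserves the filtration. The induced action on $R$ comes from the linear action of $SL_2(\mathbb C)$ on the pair $(y,y')$, with $X,X'$ fixed.

Recall that an $\mathfrak{sl}_2$-module is locally finite if both standard nilpotent generators act locally nilpotently.

**2.3.** The criterion is the following.

(a) *Let $N$ be a finitely generated $\bar{\mathcal A}$-module on which $\mathfrak s$ acts locally finitely. Then $\mathfrak r=\mathfrak r(N)$ is $\mathfrak s$-stable. If $\mathfrak s$ acts trivially on $R/\mathfrak r$, then $N=0$.*

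Choose a finite dimensional $\mathfrak s$-stable subspace $N_0$ generating $N$. The good filtration $\mathcal A_{\le k}N_0$ is $\mathfrak s$-stable, so $\operatorname{gr}N$ is an $\mathfrak s$-equivariant $R$-module. This gives the first assertion.

Now assume that $\mathfrak s$ acts trivially on $R/\mathfrak r$. Only finitely many of the quotients $\mathfrak r^j\operatorname{gr}N/\mathfrak r^{j+1}\operatorname{gr}N$ are nonzero. Each is finitely generated over $R/\mathfrak r$, whose action commutes with $\mathfrak s$. Hence only finitely many isomorphism classes of simple $\mathfrak s$-modules occur in $\operatorname{gr}N$, and therefore in $N$.

It follows that $Q^dN=0$ for some $d$. But $Q^d\ne0$ in $\bar{\mathcal A}$, as one sees from the action on $\mathbb C[\mathbf E]^{\mathbf G}$. The annihilator of $N$ is thus a nonzero two-sided ideal, and $N=0$ by 2.1(a).

**2.4.** For modules made from Gaussians, the last hypothesis of 2.3(a) is automatic:

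(a) *If $N$ is an $\bar{\mathcal A}$-subquotient of $\bigoplus_\sigma\bar{\mathcal P}^\sigma$ on which $\mathfrak s$ acts locally finitely, then $N=0$.*

By filtering $N$, we may assume that it is a subquotient of a single $\bar{\mathcal P}^\sigma$. It is then a subquotient of the part $\mathcal P_\eta$ of $\mathcal P$ on which $K$ acts by $\eta$.

Let $\theta$ be the complex linear involution of $\mathbf E$ which equals $x\mapsto x^*$ on $E$. It is transposition if $\sigma=s$, and the action of $J\in\mathbf G$ otherwise. Define an involution of $\mathbf T$ by
$$\tau(x,x')=(\theta x',\theta x).$$
It normalizes $\mathbf G$, and its centralizer in $\mathbf G$ is the complexification of $K$. Its fixed space is $L=\{x'=\theta x\}$. Since $\varphi=e^{-\pi\operatorname{tr}(x\,\theta x)}$, filtering $\mathcal P$ by degree gives $\operatorname{gr}\mathcal P=\mathbb C[L]$.

By Luna's theorem [Lu], if a reductive group $\Gamma$ acts on an affine variety $Y$ and $\Gamma_1$ is a reductive subgroup, then $Y^{\Gamma_1}/\!/N_\Gamma(\Gamma_1)\to Y/\!/\Gamma$ is finite. Apply this to $\Gamma=\langle\mathbf G,\tau\rangle$ and $\Gamma_1=\langle\tau\rangle$. It shows that $\mathbb C[L]^K$ is finite over $R$. Hence so is the module of covariants $\operatorname{gr}\mathcal P_\eta$. Thus $N$ is finitely generated, and
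$$a-\tau a\in\mathfrak r(N)\quad\text{for all }a\in R.$$

Let $e,e'\in\mathfrak s$ act as the vector fields $y\,\partial_{y'}$ and $y'\partial_y$. Then $\tau e=e'\tau$. Since $\mathfrak r(N)$ is $\mathfrak s$-stable, for $a\in R$ we have
$$ea\equiv\tau ea=e'\tau a\equiv e'a\pmod{\mathfrak r(N)}.$$
So the nonzero element $e-e'$ acts trivially on $R/\mathfrak r(N)$. As $\mathfrak s$ is simple, all of $\mathfrak s$ acts trivially, and 2.3(a) applies.

## 3. Boundary values of Gaussians

**3.1.** For $f\in\mathcal P$, put $Uf=f_{\pi i/4}$. The map $U$ is injective.

(a) *A family $f\in\bigoplus_\sigma\mathcal P^\sigma$ is null if and only if $Uf$ is null.*

For a matching family $g$, consider the function $z\mapsto\sum_\sigma[f^\sigma_z,g^\sigma]$. By 1.4(a) and dominated convergence, it is continuous on the strip $0\le\operatorname{Im}z\le\pi/4$ and holomorphic inside.

Suppose that $f$ or $Uf$ is null. Then so are its positive dilates in $y$, by 1.5(c). Hence our function vanishes on one of the two boundary lines. By the reflection principle it vanishes on the whole strip. This proves (a).

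**3.2.** For $\epsilon=\pm$, put $W_\epsilon=\{y\in W;\ w=\epsilon v^*\}$. Then $W=W_+\oplus W_-$, the sum is orthogonal for $Q$, and $Q=\epsilon|v|^2$ on $W_\epsilon$. For $\sigma=s$ both summands are copies of $\mathbb R^n$. For $\sigma=p$ they are the eigenspaces $\mathbb C^p$ and $\mathbb C^{n-p}$ of $J$.

Let $\delta_\epsilon$ be Lebesgue measure on $W_\epsilon$, viewed as a distribution on $W$. Put
$$\varphi_{\mathfrak X}=e^{-\pi\operatorname{tr}XX^*},\qquad M^\sigma_\epsilon=\mathcal D\,(\varphi_{\mathfrak X}\otimes\delta_\epsilon).$$
We have $\varphi=\varphi_{\mathfrak X}\,e^{-2\pi(Q(y_+)-Q(y_-))}$, so
$$S_1U\varphi=\varphi_{\mathfrak X}\,e^{4\pi iQ(y_-)}.$$
The Fourier transform of this function is a nonzero multiple of $\varphi_{\mathfrak X}\otimes e^{-\pi iQ}\delta_-$. Define
$$C_-=S_{1/2}\,\mathbf F\,S_1\,U,\qquad C_+=\mathbf F\,C_-.$$
Then $C_\epsilon\varphi$ is a nonzero multiple of $\varphi_{\mathfrak X}\otimes\delta_\epsilon$.

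Each of $U,S_t,\mathbf F$ commutes with $K$ and $\mathfrak g$. Each also transforms the action of $\mathcal D$ by an automorphism which is independent of $\sigma$ and preserves $\mathcal A$ and $\mathfrak s$. With 3.1(a) and 1.5(c) this gives:

(a) *$C_\epsilon$ maps $\mathcal P^\sigma$ bijectively onto $M^\sigma_\epsilon$, and $(\mathcal P^\sigma)^0$ onto $(M^\sigma_\epsilon)^0$. The elements of $M^\sigma_\epsilon$ are admissible. A family $f$ is null if and only if $C_\epsilon f$ is null.*

Define $e_\epsilon\in\mathfrak s$ by $C_\epsilon e_\epsilon=QC_\epsilon$. Since $F^{-1}QF$ is a nonzero multiple of $\square$, an automorphism of $\mathfrak s$ carries $e_-,e_+$ to nonzero multiples of $Q,\square$. So 2.4(a) takes the following form.

(b) *An $\bar{\mathcal A}$-subquotient of $\bigoplus_\sigma\bar{\mathcal P}^\sigma$ is zero if, for both signs $\epsilon$, the function $Q$ acts locally nilpotently on its image under $C_\epsilon$.*

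The two images are Fourier transforms of each other. The hypothesis says that both are supported on the cone $Q=0$.

## 4. Descent and transfer

**Theorem 4.1.** *Let $n\ge0$.*

(a) *We have $O^s(\mathcal P^s)=\bigoplus_pO^p(\mathcal P^p)$. That is, 0.3(a) holds.*

(b) *For every $\sigma$, the kernel of $O^\sigma$ on $\mathcal P^\sigma$ is $(\mathcal P^\sigma)^0$. Hence transfer defines an isomorphism of $\mathcal A$-modules $\bar{\mathcal P}^s\cong\bigoplus_p\bar{\mathcal P}^p$.*

(c) *For $p\in[0,n]$, the $\mathcal A$-module $\bar{\mathcal P}^p$ is generated by $\varphi$.*

For $n=0$ every $E^\sigma$ is a point and there is nothing to prove. Until the end of the section we take $n\ge1$ and assume the theorem for $n-1$. Objects attached to $n-1$ carry a subscript $1$.

**4.2.** Fix $\epsilon$ and write $M=M^\sigma_\epsilon$. If $W_\epsilon=0$, then $Q$ is locally nilpotent on $M$. In 4.2–4.6 we assume $\nu:=\dim_{\mathbb R}W_\epsilon>0$.

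Let $v_0$ be the last standard basis vector and $y_0=(v_0,\epsilon v_0^*)$. After reordering the diagonal entries of $J$, we have $y_0\in W_\epsilon$. Write $X\in\mathfrak X$ as
$$X=\begin{pmatrix}X_1&v_1\\ w_1&\rho\end{pmatrix},\qquad x_1=(X_1,v_1,w_1).$$
This identifies $\mathfrak X$ with $E_1\times\mathbb R$ for a real form $E_1$ in rank $n-1$, and identifies the stabilizer of $y_0$ in $H$ with $H_1$.

If $\sigma=s$, then $E_1$ is the split form. If $J=\operatorname{diag}(J_1,\epsilon)$, then $E_1$ is defined by $\epsilon J_1$. Thus the forms with $W_\epsilon\ne0$ correspond bijectively to all the forms in rank $n-1$.

The space of polynomial multiples of $\varphi_{\mathfrak X}$ is
$$\mathcal P(\mathfrak X)=\mathcal P_1\otimes\mathbb C[\rho]e^{-\pi\rho^2}.$$
For $m\in\mathcal P(\mathfrak X)$ we view $O_1(m)$ as a function on $B_1'\times\mathbb R$.

Let $x=(X,\sqrt t\,y_0)$ with $t>0$, and let $\chi,\chi_1$ be the characteristic polynomials of $X,X_1$. Then
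$$w(\lambda-X)^{-1}v=\epsilon t\,\frac{\chi_1(\lambda)}{\chi(\lambda)},\qquad \frac{\chi(\lambda)}{\chi_1(\lambda)}=\lambda-\rho-w_1(\lambda-X_1)^{-1}v_1.$$
Each of $x,x_1$ is regular exactly when $\chi,\chi_1$ are coprime. Hence $\operatorname{inv}(x)=\iota(\operatorname{inv}(x_1),\rho,t)$ for a diffeomorphism
$$\iota:B_1'\times\mathbb R\times\mathbb R_{>0}\longrightarrow\{b\in B';\ \epsilon Q(b)>0\}$$
which is independent of $\sigma$. For $\sigma=s$, column operations give $\omega(x)=(-1)^{n-1}\omega_1(x_1)$.

**4.3.** For $m\in\mathcal P(\mathfrak X)$ and an integer $j\ge0$, define a measure $\mu(m,j)$ on $E$ by
$$\mu(m,j)(g)=\int_0^\infty\!\!\int_{\mathfrak X}m(X)\,g(X,\sqrt t\,y_0)\,t^j\,dX\,dt.$$
Let $c$ be a matrix coefficient of a finite dimensional representation of $K$, with $c(-k)=c(k)$. Put
$$I_c(m,j)=\int_Kc(k)\,\eta(k)\;k\cdot\mu(m,j)\,dk.$$
We write $I$ when $c=1$. Note that $QI_c(m,j)=\epsilon I_c(m,j+1)$.

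(a) *For $j$ large, $I_c(m,j)\in M$.*

The group $K$ is transitive on the sphere $|v|=1$ in $W_\epsilon$. In polar coordinates, with $r=|v|$,
$$I_c(m,j)=r^{2j+2-\nu}\,\Phi(X,y/r)\,\delta_\epsilon.$$
Here $\Phi$ is a $K$-finite function on the sphere, independent of $j$, with values in a finite dimensional subspace of $\mathcal P(\mathfrak X)$. It is therefore the restriction of a polynomial in $y$.

The element $-1\in K$ acts trivially on $\mathfrak X$, and $\eta(-1)=(-1)^\nu$ for every $\sigma$. So $\Phi(X,-y)=(-1)^\nu\Phi(X,y)$, and we can choose the polynomial with all its degrees congruent to $\nu$ modulo $2$. Since $r^2$ is a polynomial, (a) follows.

(b) *If $m\in\mathcal P_1^0\otimes\mathbb C[\rho]e^{-\pi\rho^2}$, then $I(m,j)\in M^0$ for $j$ large.*

Here $\mathcal P_1^0$ is the subspace $(\mathcal P_1)^0$ of 0.6. For $k\in K_1$ we have $I(k\cdot m,j)=\eta(k)I(m,j)$. For $\xi\in\operatorname{Lie}H_1$ we have $\mu(\xi m,j)=\xi\mu(m,j)$, because $\xi y_0=0$. Write $\operatorname{Ad}(k)\xi=\sum_lc_l(k)\xi_l$ in a basis $(\xi_l)$ of $\operatorname{Lie}H$. The $c_l$ are even, and
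$$I(\xi m,j)=\sum_l\xi_lI_{c_l}(m,j).$$
Now (b) follows from (a).

**4.4.** Away from $Q=0$, these measures account for all of $M/M^0$:

(a) *For $u\in M$ there is $d\ge0$ such that $Q^du$ is congruent modulo $M^0$ to a finite sum $\sum_jI(m_j,j)$.*

Let $M_{\le k}\subset M$ consist of the distributions involving at most $k$ derivatives normal to $W_\epsilon$. It is stable under polynomials and under polynomial vector fields tangent to $\mathfrak X\times W_\epsilon$.

Fix $y'=(v',-\epsilon v'^*)\in W_{-\epsilon}$. For $y=(v,\epsilon v^*)\in W_\epsilon$, put
$$\xi(y)=|v|^2(v'v^*+vv'^*)-(v'^*v)\,vv^*.$$
This is a Hermitian element of $\operatorname{Lie}H$. Indeed, it is real symmetric if $\sigma=s$; otherwise $v'^*v=0$ and it anticommutes with $J$. We have $\xi(y)v=|v|^4v'$, and hence $\xi(y)y=Q(y)^2y'$.

Write $\xi(y)=\sum_la_l(y)\xi_l$, and extend the $a_l$ to polynomials on $W$. The vector field $Q^2\partial_{y'}-\sum_la_l\xi_l$ is tangent to $\mathfrak X\times W_\epsilon$. So for $u\in M_{\le k}$,
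$$Q^2\partial_{y'}u\in\sum_l\xi_l(a_lu)+M_{\le k}.$$
Thus $Q^2M_{\le k+1}\subset M_{\le k}+\mathfrak gM$, and it is enough to treat $u\in M_{\le0}$.

Such a $u$ is $\Phi(X,y)\delta_\epsilon$, where $\Phi$ is a polynomial in $y$ with values in $\mathcal P(\mathfrak X)$. Averaging over $K$, we may assume $k\cdot u=\eta(k)u$. Taking $k=-1$ shows that $\Phi(X,ry_0)=\sum_lm'_l(X)r^l$ with $l\equiv\nu\pmod2$. In polar coordinates, $u$ is then a constant times $\sum_lI(m'_l,(l+\nu-2)/2)$. This proves (a).

Multiplying by a further power of $Q$ makes all the exponents $j$ in (a) as large as we wish, and changes the functions $m_j$ only by a sign.

**4.5.** There is a constant $c_\sigma\ne0$ such that, for $g\in\mathcal S(E)$ and $j$ large,
$$[I(m,j),g]=c_\sigma\int O_1(m)(b_1,\rho)\;O(g)(\iota(b_1,\rho,t))\;t^j\,db_1\,d\rho\,dt.\tag{a}$$

To see this, note that the $K$-average of $|\mu(m,j)|$ is bounded by a positive measure in $M_{\le0}$, which is admissible by 3.2(a). We may therefore integrate over $H$ first. With $x=(X,\sqrt t\,y_0)$, the left side of (a) becomes
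$$\int_0^\infty\!\!\int_{\mathfrak X}m(X)\,\omega(x)\,O(g)(\operatorname{inv}(x))\,t^j\,dX\,dt.$$
Now apply 4.2, and 1.1(a) in rank $n-1$.

Recall that $\iota$ is independent of $\sigma$, and that $\gamma_g$ can be any element of $C_c^\infty(B')$. So (a) implies:

(b) *A family of finite sums $\big(\sum_jI(m_j^\sigma,j)\big)_\sigma$, with all $j$ large, is null if and only if $\sum_\sigma c_\sigma O_1(m^\sigma_j)=0$ for every $j$.*

Here the components with $W_\epsilon=0$ are taken to be zero.

**4.6.** Invariant operators can be lifted from rank $n-1$:

(a) *For $a_1\in\mathcal A_1\otimes\mathbb C[\rho]$ there are $a\in\mathcal A$ and $d\ge0$ such that $aI(m,j)=I(a_1m,j+d)$ for all $m,j$.*

View $a_1$ as a differential operator in $X$. It is invariant under $GL_{n-1}(\mathbb C)\times GL_1(\mathbb C)$, which is the stabilizer of the idempotent $v_0v_0^*$. Where $Q\neq0$, the matrix $vw/Q$ is conjugate to this idempotent. Conjugating $a_1$ accordingly gives an equivariant regular family of operators in $X$, parametrized by the complex pairs $(v,w)$ with $Q\ne0$. For large $d$, its product with $(\epsilon Q)^d$ is an element $a\in\mathcal A$. This operator involves no derivatives in $y$ and commutes with $K$, so it satisfies (a).

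**4.7.** We now prove the theorem. Let $Z\subset\bigoplus_\sigma\mathcal P^\sigma$ be the $\mathcal A$-module of null families. It contains every $(\mathcal P^\sigma)^0$. Let $Z'$ and $Z''$ be its projections to $\mathcal P^s$ and $\bigoplus_p\mathcal P^p$. By 1.5(b), the theorem says that the modules
$$N_1=\mathcal P^s/Z',\qquad N_2=\Big(\bigoplus_p\mathcal P^p\Big)\Big/Z'',$$
$$N_3=(Z\cap\mathcal P^\sigma)/(\mathcal P^\sigma)^0,\qquad N_4=\mathcal P^p/\big((\mathcal P^p)^0+\mathcal A\varphi\big)$$
are zero. They are subquotients of $\bigoplus_\sigma\bar{\mathcal P}^\sigma$. By 3.2(b), it is enough to fix $\epsilon$ and show that $Q$ is locally nilpotent on their images under $C_\epsilon$. Elements of components with $W_\epsilon=0$ are killed by a power of $Q$, so we need only consider the other components.

*The modules $N_1$ and $N_2$.* By 4.4(a), for $N_1$ it is enough to consider an element $I(m^s,j)$. By 4.1(a) in rank $n-1$, and the bijection of real forms in 4.2, there are $m^p$ such that
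$$c_sO_1(m^s)+\sum_pc_pO_1(m^p)=0.$$
For $d$ large, the family $(I(m^\sigma,j+d))_\sigma$ lies in $\bigoplus_\sigma M^\sigma_\epsilon$ by 4.3(a), and it is null by 4.5(b). So $Q^d$ kills the class of $I(m^s,j)$. For $N_2$, exchange the roles of the split and unitary sides.

*The module $N_3$.* Let $u\in M$ be null. By 4.4(a), some $Q^du$ is congruent modulo $M^0$ to a sum $\sum_jI(m_j,j)$ with all $j$ large. This sum is null, so $O_1(m_j)=0$ for all $j$, by 4.5(b). By 4.1(b) in rank $n-1$, each $m_j$ satisfies the hypothesis of 4.3(b). Hence a further power of $Q$ takes $u$ into $M^0$.

*The module $N_4$.* Here $\eta=1$, and $C_\epsilon\varphi$ is a nonzero multiple of $I(\varphi_{\mathfrak X},\nu/2-1)$. Let $m\in\mathcal P(\mathfrak X)$. By 4.1(c) in rank $n-1$, we can write $m=a_1\varphi_{\mathfrak X}+m'$, with $a_1$ as in 4.6(a) and $m'$ as in 4.3(b). These two statements show that $I(m,j)\in\mathcal A\,C_\epsilon\varphi+M^0$ for all large $j$. Now apply 4.4(a).

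This completes the proof of Theorem 4.1.

## 5. Density of regular orbital integrals

In this section we fix one real form. For $\sigma=s$ we also allow $\eta=\omega=1$; the statements 1.1(a), 1.4(a) and 1.5(a) remain valid with this choice. Let $\mathcal K\subset\mathcal S(E)$ be the kernel of $O$. Call a tempered distribution $T$ *equivariant* if $T(f\circ h)=\eta(h)T(f)$ for all $h\in H$.

**Theorem 5.1.** *Every equivariant tempered distribution on $E$ vanishes on $\mathcal K$. Equivalently, the regular orbital integrals span a weakly dense subspace of the space of these distributions.*

The two statements are equivalent by the Hahn–Banach theorem. We prove the first by induction on $n$, the case $n=0$ being trivial.

**5.2.** Let $T$ be equivariant, and let $f\in\mathcal K$ be supported over a compact subset $\Omega$ of $B$.

(a) *If $\epsilon Q>0$ on $\Omega$, then $T(f)=0$.*

We may assume $W_\epsilon\neq0$, since otherwise $f=0$. Put $Y=\mathfrak X\times\mathbb R_{>0}$. The map $(h,X,t)\mapsto h(X,\sqrt t\,y_0)$ makes $H\times Y$ a Nash principal $H_1$-bundle over $\{\epsilon Q>0\}$. Integration along its fibres is surjective on Schwartz functions [AG, Appendix B]. Choose a preimage $\tilde f$ of $f$ with compact support in $t$, and put
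$$f_1=\int_H\eta(h)\tilde f(h,\cdot)\,dh.$$

The pullback of $T$ to $H\times Y$ is equivariant under left translations. Hence $T(f)=T_1(f_1)$ for a tempered distribution $T_1$ on $Y$. It is $(H_1,\eta)$-equivariant because $H$ and $H_1$ are unimodular. Moreover $O_1(f_1)=\pm\,O(f)\circ\iota=0$.

Expand $f_1$ in Hermite functions of $(\rho,t)$, and multiply the series by a compactly supported cutoff in $t>0$ equal to $1$ on the support of $f_1$. The coefficients lie in $\mathcal K_1$, so $T_1$ kills each term by induction. This proves (a).

(b) *If some $q_k$ has no zero on $\Omega$, then $T(f)=0$.*

By a partition of unity we may take $\Omega$ to be a small neighbourhood of a point $b$. Choose $c\in\mathbb R$ such that $\det(1+cX^k)$ and $q_0+2cq_k+c^2q_{2k}$ are nonzero at $b$. The map
$$(X,v,w)\mapsto\big(X,\ (1+cX^k)v,\ w(1+cX^k)\big)$$
is an $H$-equivariant automorphism of $\{\det(1+cX^k)\ne0\}$ which preserves regular points. It carries $f$ to a function as in (a). Multiply $T$ by a cutoff on $B$ equal to $1$ near $\Omega$, transport it by the same map, and apply (a).

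**5.3.** By 1.5(a), a function $f$ lies in $\mathcal K$ if and only if $[f,g]=0$ for all $g\in\mathcal S(E)$. It follows that $\mathcal K$ is stable under $\mathcal A$, under $F$, under multiplication by $e^{it\operatorname{tr}X^2}$, and under the Fourier transform $F_{\mathfrak X}$ in $X$ for the trace form. So all these operators act on the space $\Lambda$ of restrictions to $\mathcal K$ of equivariant tempered distributions. In particular $\Lambda$ is an $\bar{\mathcal A}$-module.

(a) *Each $q_k$ is locally nilpotent on $\Lambda$.*

Let $T$ be equivariant, let $f\in\mathcal K$, and let $\psi\in C_c^\infty(\mathbb R)$ equal $1$ near $0$. For $t>0$, the function $(1-\psi(q_k/t))\,q_k^df$ is a limit in $\mathcal S(E)$ of functions as in 5.2(b). Hence
$$T(q_k^df)=T\big(\psi(q_k/t)\,q_k^df\big).$$
If $d$ exceeds the order of $T$, the right side tends to $0$ as $t\to0$. This proves (a).

**5.4.** Let $\ell\in\Lambda$, $N=\bar{\mathcal A}\ell$ and $\mathfrak r=\mathfrak r(N)$. By 5.3(a) and Fourier transform, $Q$ and $\square$ are locally nilpotent on $N$. So $\mathfrak s$ acts locally finitely, and $\mathfrak r$ is $\mathfrak s$-stable.

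The conjugates of $q_k$ by the operators $F_{\mathfrak X}^{-1}e^{it\operatorname{tr}X^2}F_{\mathfrak X}$ are also locally nilpotent on $\Lambda$. Their symbols therefore lie in $\mathfrak r$. Thus
$$w(X+cX')^kv\in\mathfrak r\tag{a}$$
for infinitely many $c$, and hence for all $c\in\mathbb C$.

Put $P=(v\ \ v')$ and $P^\vee=\binom{w'}{-w}$. By the first fundamental theorem of invariant theory, $R$ is generated by the traces of words $\alpha$ in $X,X'$ and by the entries of the $2\times2$ matrices $P^\vee\alpha P$. The group $SL_2(\mathbb C)$ fixes the former and conjugates the latter matrices.

(b) *Each $P^\vee\alpha P$ is a scalar matrix modulo $\mathfrak r$.*

We use induction on the length $k$ of $\alpha$. The moment map is a multiple of $[X,X']+PP^\vee$. Since $(\mathcal D\mathfrak g)^{\mathbf G}$ kills $N$, for any words $\alpha_1,\alpha_2$ we have
$$P^\vee\alpha_1[X,X']\alpha_2P\equiv-(P^\vee\alpha_1P)(P^\vee\alpha_2P)\pmod{\mathfrak r}.$$
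By the induction hypothesis, the traceless part of $P^\vee\alpha P$ modulo $\mathfrak r$ therefore depends only on how many letters of $\alpha$ equal $X'$.

On the other hand, the function in (a) is, up to sign, an off-diagonal entry of $P^\vee(X+cX')^kP$. As $\mathfrak r$ is $\mathfrak s$-stable, the whole traceless part of this matrix vanishes modulo $\mathfrak r$. Comparing coefficients of powers of $c$ gives (b).

By (b), $\mathfrak s$ acts trivially on $R/\mathfrak r$. So $N=0$ by 2.3(a). Hence $\Lambda=0$, which proves Theorem 5.1.
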